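\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\normalfont(\roman*)}}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator*{\Lim}{Lim}
\newcommand{\cc}{\mathfrak c}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}

\begin{document}

\title[The injective dimension of $c_0$]{Invariant means on Abelian groups and\\ the infinite injective dimension of $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that the Banach space $c_0$ has infinite injective dimension. The dimension was known to be at least $2$ and, by a recent theorem of Lambie-Hanson and Schrittesser, at least $3$ under the Continuum Hypothesis. More generally, there is no exact sequence $0\to c_0\to J^0\to\dots\to J^n\to 0$ in which every $J^k$ admits a vector-valued invariant mean on the free Abelian group of rank continuum. Thus $c_0$ has no finite resolution by spaces complemented in their biduals. The proof combines the gluing of operators by invariant means, as in the work of Goucher and Kania, with a Ramsey-type theorem on bounded chain maps of a simplex.
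\end{abstract}
\maketitle

\section{Introduction and the main result}

A real or complex Banach space is \emph{injective} if it is complemented in every Banach space that contains it. Any Banach space $X$ embeds into an injective one, so does the quotient by the image of $X$, and so forth. It is natural to ask whether this process can terminate. By a \emph{resolution} of $X$ of length $n$ we mean an exact sequence
\begin{equation}\label{res}
0\longrightarrow X\overset{d}{\longrightarrow} J^0\overset{d}{\longrightarrow} J^1\overset{d}{\longrightarrow}\cdots\overset{d}{\longrightarrow} J^n\longrightarrow 0
\end{equation}
of Banach spaces and bounded linear operators. The \emph{injective dimension} of $X$ is the least length of a resolution in which all the spaces $J^k$ are injective, and it is infinite if there is no such resolution. Equivalently, it is the least $n$ such that $\Ext^{n+1}(Z,X)=0$ for all Banach spaces $Z$. We refer to \cite{ccg} for background.

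Phillips \cite{phillips} showed that $c_0$ is not complemented in $\ell_\infty$, and Amir \cite{amir} that $\ell_\infty/c_0$ is not injective either (see also \cite{rosenthal}). Hence the injective dimension of $c_0$ is at least $2$. Lambie-Hanson and Schrittesser \cite{lhs} have recently raised this bound to $3$, assuming the Continuum Hypothesis; we know of no better estimate. We answer the following question, which they describe as a fundamental open problem in the homological theory of Banach spaces.

\begin{quote}
\emph{What is the injective dimension of $c_0$? In particular, is it finite?}
\end{quote}

We treat it as a question about complementability in the bidual. Let $J$ be a Banach space and $G$ an Abelian group. A \emph{$J$-valued invariant mean} on $G$ is a bounded linear operator $M\colon\ell_\infty(G,J)\to J$ that is invariant under translations and sends each constant function to its value. Such means exist whenever $J$ is complemented in $J^{**}$ \cite[Theorem~1]{bustos}, for instance when $J$ is a dual space or an injective one. Building on \cite{bustos,kania}, Goucher and Kania \cite{gk} proved the converse using only the free Abelian group of rank $|J^{**}|$. Their idea is that an invariant mean on a large free Abelian group acts as a limit along a directed set, and so glues finite-dimensional solutions of a linear problem into a global one. They glue the operators given by the principle of local reflexivity. We shall glue finite-rank homotopies of a cochain complex, one degree at a time.

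We write $\cc$ for the cardinality of the continuum. No axioms beyond ZFC are assumed.

\begin{tha}
Let $X$ be a Banach space with a complemented subspace isomorphic to $c_0$ or to $\ell_\infty/c_0$. Then:
\begin{enumerate}
\item $X$ has no resolution \eqref{res} such that, for every $k$, there is a $J^k$-valued invariant mean on the free Abelian group of rank $\cc$;
\item $X$ has no resolution \eqref{res} in which every $J^k$ is complemented in its bidual;
\item the injective dimension of $X$ is infinite;
\item there is a Banach space $Z$ of density at most $\cc$ such that $\Ext^n(Z,X)\neq0$ for every $n\geqslant1$.
\end{enumerate}
\end{tha}

By the above discussion, (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii). Clauses (i) and (iv) will be proved together in Section~\ref{proofs}.

By Sobczyk's theorem \cite{sobczyk}, Theorem~A covers every separable space containing $c_0$; the same theorem shows that for $X=c_0$ the space $Z$ cannot be separable. Clause (ii) implies that none of the spaces $X_0=X$, $X_{n+1}=X_n^{**}/X_n$ is complemented in its bidual, because the sequence
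\[
0\to X\to X_0^{**}\to\dots\to X_{n-1}^{**}\to X_n\to0
\]
is exact. A consequence for condensed Abelian groups is given at the end of the paper.

\begin{remark}
The mere fact that $X$ is not complemented in $X^{**}$ does not imply (ii). The kernel $D$ of a quotient map from $\ell_1$ onto $L_1[0,1]$ is not complemented in its bidual \cite{lind}. Nevertheless, both $\ell_1$ and $L_1[0,1]$ are complemented in theirs, and $0\to D\to\ell_1\to L_1[0,1]\to0$ is a resolution.
\end{remark}

Theorem~A rests on a finite combinatorial statement, for which we need some notation. For a finite set $V$ and $k\geqslant-1$, let $C_k(V)=\ell_1(V^{k+1})$ be the space of \emph{$k$-chains}. We identify tuples with unit vectors, and $C_{-1}(V)$ with the scalar field. If $\tau=(t_0,\dots,t_k)$, then $\partial_i\tau$ is $\tau$ with $t_i$ deleted, and the boundary operator is given by $\partial\tau=\sum_{i=0}^k(-1)^i\partial_i\tau$. For a chain $c$ and a set $B$ put
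\[
\|c\|_B=\sum\big\{|c(\tau)|\colon \text{some entry of $\tau$ belongs to }B\big\}.
\]
Intervals such as $[z,r]$ will consist of integers. A \emph{$k$-simplex} is a strictly increasing $(k+1)$-tuple of integers.

\begin{thb}
For every integer $m\geqslant1$ and every $C>0$ there is a positive integer $r$ with the following property. Suppose that to each simplex $\sigma=(x_0,\dots,x_k)$ in $[0,r]$, where $0\leqslant k\leqslant m$, there are assigned a positive measure $\nu_\sigma$ on $[0,r]$ and chains $c_z(\sigma)\in C_k([z,r])$ $(0\leqslant z\leqslant x_0)$ such that
\begin{enumerate}
\item $\partial c_z(\sigma)=\sum_{i=0}^k(-1)^ic_z(\partial_i\sigma)$, where $c_z(\varnothing)=1$;
\item $\|c_z(\sigma)\|_B\leqslant\nu_\sigma(B)$ for every $B\subseteq[0,r]$;
\item $\nu_\sigma([0,r])\leqslant C$, and $\nu_\sigma([x_k+j,r])\leqslant C2^{-j}$ for every $j\geqslant1$.
\end{enumerate}
Then $c_z(\sigma)\neq0$ for some $m$-simplex $\sigma$ and some $z$.
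\end{thb}

It is essential both that $\nu_\sigma$ does not depend on $z$ and that it decays to the right of $\sigma$. Without the first requirement, $c_z$ could send every vertex to $z$ and all higher simplices to zero. Without the second, it could do the same with $r$ in place of $z$.

For $m=1$ our argument is a version of Ditor's method of estimating norms of averaging operators \cite{ditor}, which Avil\'es and Todorcevic \cite{at} combined with multiple gaps to explain the non-injectivity of $\ell_\infty/c_0$. Theorem~B is what allows an argument of this type to reach every degree.

\section{Auxiliary facts}

We fix a set $\Gamma\supseteq\N$ of cardinality $\cc$ and denote by $\Fin\Gamma$ the family of its finite subsets, directed by inclusion. Operators are bounded and linear.

Let us say that a Banach space $J$ has the \emph{gluing property}, with constant $\lambda$, if the following holds. For every Banach space $E$ of density at most $\cc$ and every bounded family of operators $u_F\colon E\to J$ ($F\in\Fin\Gamma$) there is an operator $u\colon E\to J$ such that $\|u\|\leqslant\lambda\sup_F\|u_F\|$ and
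\[
ux=\lim_F u_Fx\quad\text{whenever this limit exists in norm.}
\]
This property clearly passes to finite direct sums.

The first part of the next lemma is the argument of Goucher and Kania \cite[Lemma~2.1 and the proof of Theorem~A]{gk}. As our directed set consists of finite sets rather than of finite-dimensional subspaces, the support map can replace the monoid structure constructed there.

\begin{lemma}\label{glue}
A Banach space $J$ has the gluing property in each of the following cases:
\begin{enumerate}
\item there is a $J$-valued invariant mean on $G=\Z^{(\Gamma)}$;
\item $\Ext^1(Z,J)=0$ for every Banach space $Z$ of density at most $\cc$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $M$ be the mean. Suppose that $f\in\ell_\infty(G,J)$ is supported on $\{g\colon g(\gamma)=0\}$ for some $\gamma\in\Gamma$. The translates of $f$ by the multiples of the $\gamma$th generator have disjoint supports. Adding $N$ of them gives $N\|Mf\|\leqslant\|M\|\|f\|$, so $Mf=0$. By linearity, for each $F_0\in\Fin\Gamma$ the mean annihilates all functions supported on $\{g\colon F_0\not\subseteq\supp g\}$.

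Define $ux=M(g\mapsto u_{\supp g}\,x)$. Then $\|u\|\leqslant\|M\|\sup_F\|u_F\|$. If $\|u_Fx-y\|\leqslant\varepsilon$ for all $F\supseteq F_0$, then $\|ux-y\|\leqslant\|M\|\varepsilon$ by the previous paragraph. Thus $u$ is as required.

(ii) If $E$ has density at most $\cc$ and $E_0\subseteq E$ is a closed subspace, then $\Ext^1(E/E_0,J)=0$, so every operator $E_0\to J$ extends to $E$. There is a constant $\lambda$, independent of $E_0$ and $E$, such that every contraction has an extension of norm at most $\lambda$. Otherwise, the $\ell_1$-sum of counterexamples for $\lambda=1,2,\dots$ would give an operator with no extension at all. Apply this to the closed subspace $E_0$ of those $x$ for which $(u_Fx)_F$ converges, and to the operator $x\mapsto\lim_Fu_Fx$.
\end{proof}

A standard dimension shift reduces the case of $c_0$ to that of $\ell_\infty/c_0$.

\begin{lemma}\label{shift}
Suppose that $X$ contains a complemented copy of $c_0$ and has a resolution \eqref{res} by spaces with the gluing property. Then some Banach space containing a complemented copy of $\ell_\infty/c_0$ has such a resolution too.
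\end{lemma}

\begin{proof}
We may assume that $X\subseteq J^0$ and, appending a zero space if necessary, that $n\geqslant1$. Take operators $\iota\colon c_0\to X$ and $q\colon X\to c_0$ with $q\iota=I$. Gluing the operators $x\mapsto\iota(x\mathbf 1_{F\cap\N})$ on $\ell_\infty$, we obtain an extension $\tilde\iota\colon\ell_\infty\to J^0$ of $\iota$. Since $\ell_\infty$ is injective, $q$ extends to $\tilde q\colon J^0\to\ell_\infty$. These extensions induce operators $\iota'\colon\ell_\infty/c_0\to J^0/X$ and $q'\colon J^0/X\to\ell_\infty/c_0$.

Let $Q\colon\ell_\infty\to\ell_\infty/c_0$ be the quotient map. As $\tilde q\tilde\iota-I$ vanishes on $c_0$, it equals $SQ$ for some operator $S\colon\ell_\infty/c_0\to\ell_\infty$. It follows that $q'\iota'-QS=I$, so the identity of $\ell_\infty/c_0$ factors through $Y=(J^0/X)\oplus\ell_\infty$. The required resolution is
\[
0\to Y\to J^1\oplus\ell_\infty\to J^2\to\dots\to J^n\to0.\qedhere
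\]
\end{proof}

We identify $\ell_\infty/c_0$ with $C(K)$, where $K=\beta\N\setminus\N$. For a positive integer $r$ consider the trees
\[
\Lambda=\Gamma^{\leqslant r}\qquad\text{and}\qquad T=\{0,1\}^{\leqslant r}
\]
of sequences of length at most $r$. We write $|v|$ for the length of $v$, $v|z$ for its initial segment of length $z$, and $v\gamma$ for $v$ followed by $\gamma$. The relation $u\preceq v$ means that $u$ is an initial segment of $v$. The next lemma contains all that we use about $K$.

\begin{lemma}\label{tree}
For every $r$ there exist clopen sets $U_v\subseteq K$, points $p_v\in K$ and labels $\bar v\in T$ $(v\in\Lambda)$, as well as free ultrafilters $\U_{v,0},\U_{v,1}$ on $\Gamma$ $(|v|<r)$, such that
\begin{enumerate}
\item $U_\varnothing=K$, and the sets $U_{v\gamma}$ $(\gamma\in\Gamma)$ are pairwise disjoint subsets of $U_v$;
\item $p_v\in U_u$ if and only if $u\preceq v$;
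\item $\lim_{\gamma\to\U_{v,e}}p_{v\gamma}=p_v$ for both $e=0$ and $e=1$;
\item the map $v\mapsto\bar v$ preserves length and $\preceq$, and $\{\gamma\colon\overline{v\gamma}=\bar ve\}\in\U_{v,e}$ for $e=0,1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every infinite subset of $\N$ carries an almost disjoint family of $\cc$ infinite sets. Hence there are non-empty clopen sets satisfying (i).

For $|v|=r$ choose $p_v\in U_v$ arbitrarily. Suppose that $|v|<r$ and that the points $p_{v\gamma}\in U_{v\gamma}$ have been chosen. By Posp\'{\i}\v{s}il's theorem there are $2^{2^{\cc}}$ free ultrafilters on $\Gamma$, whereas $|K|=2^{\cc}$. Therefore $(p_{v\gamma})_{\gamma\in\Gamma}$ has the same limit along two distinct free ultrafilters $\U_{v,0}$ and $\U_{v,1}$. Call this limit $p_v$. It lies in the closed set $U_v$. It lies in no $U_{v\gamma}$, since this open set contains just one member of the family. This gives (ii) and (iii).

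Finally, pick $A_v\in\U_{v,0}\setminus\U_{v,1}$ and give the root the empty label. Put $\overline{v\gamma}=\bar v0$ for $\gamma\in A_v$ and $\overline{v\gamma}=\bar v1$ otherwise.
\end{proof}

We shall also need a finite disjointification lemma, in the spirit of Rosenthal's lemma \cite{rosenthal}.

\begin{lemma}\label{ramsey}
Given $m,N\in\N$ and $C,\varepsilon>0$, there is $N_0$ with the following property. Let $R\subseteq\N$ have $N_0$ elements. For each $k$-simplex $\sigma$ in $R$, $0\leqslant k\leqslant m$, let $\nu_\sigma$ be a positive measure on $\Z$ of mass at most $C$. Then there is $H\subseteq R$ with $|H|\geqslant N$ such that
\[
\nu_\sigma([y,y'))\leqslant\varepsilon
\]
whenever $\sigma$ is such a simplex in $H$, the points $y<y'$ belong to $H$, and $[y,y']$ contains no entry of $\sigma$.
\end{lemma}

\begin{proof}
For $0\leqslant k\leqslant m$, colour each subset $\{y_0<\dots<y_{k+2}\}$ of $R$ by the set of those $i\in[0,k+1]$ for which $\nu_\sigma([y_i,y_{i+1}))>\varepsilon$, where $\sigma$ lists the $k+1$ points other than $y_i$ and $y_{i+1}$. If $N_0$ is large enough, then the finite Ramsey theorem gives a set $H$, homogeneous for all these colourings, with $|H|\geqslant N$ and $|H|>m+2+C/\varepsilon$.

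It suffices to show that the common colour is empty for each $k$. Suppose that it contains $i$. Let $\sigma$ consist of the $i$ smallest and the $k+1-i$ largest elements of $H$. Consecutive pairs of the remaining elements determine $|H|-k-2>C/\varepsilon$ disjoint half-open intervals, each of $\nu_\sigma$-measure greater than $\varepsilon$. This is impossible.
\end{proof}

\section{Proofs of the main results}\label{proofs}

We prove Theorem~B first. The plan is to find an $m$-simplex and one block of integers around each of its vertices, so that the chain assigned to a face almost avoids the blocks of the missing vertices. A degree computation then shows that the top chain is non-zero.

\begin{proof}[Proof of Theorem B]
Put $\varepsilon=1/(2m(m+1))$ and choose an integer $s\geqslant1$ with $C2^{-s}\leqslant\varepsilon$. Take $N_0$ from Lemma~\ref{ramsey} for $N=2m+2$, and let $r=N_0s$.

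Given measures and chains as in the statement, apply the lemma to $R=\{s,2s,\dots,N_0s\}$ and pick $y_0<\dots<y_{2m+1}$ in the resulting set $H$. Put $z=y_0$ and $x_j=y_{2j+1}$ for $0\leqslant j\leqslant m$. The blocks
\[
B_j=[y_{2j},y_{2j+2})\quad(0\leqslant j<m),\qquad B_m=[y_{2m},r]
\]
form a partition of $[z,r]$. For every non-empty face $\sigma$ of $(x_0,\dots,x_m)$ we have
\begin{equation}\label{avoid}
\|c_z(\sigma)\|_{B_j}\leqslant\nu_\sigma(B_j)\leqslant\varepsilon\qquad\text{if $x_j$ is not an entry of }\sigma.
\end{equation}
For $j<m$ this follows from the choice of $H$. For $j=m$ it follows from (iii), because the last entry of $\sigma$ is then at most $y_{2m}-s$.

Let $\omega_{-1}=1$, and for $0\leqslant k\leqslant m$ define a function on $[z,r]^{k+1}$ by
\[
\omega_k(t_0,\dots,t_k)=\det\big(\mathbf 1_{B_i}(t_l)\big)_{0\leqslant i,l\leqslant k}.
\]
We regard $\omega_k$ as a functional on $C_k([z,r])$. Each column of the matrix has at most one non-zero entry, so $|\omega_k|\leqslant1$. Moreover, $\omega_k(\tau)=0$ unless $\tau$ has an entry in each of $B_0,\dots,B_k$.

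Let $\tau=(t_0,\dots,t_k)$. By Laplace expansion along the last row, $(-1)^k\omega_{k-1}(\partial\tau)$ is the determinant whose rows are the values of $\mathbf 1_{B_0},\dots,\mathbf 1_{B_{k-1}},1$ at $t_0,\dots,t_k$. Subtracting the other rows from the last one turns it into $\mathbf 1_{B_k}+\mathbf 1_{B_{k+1}\cup\dots\cup B_m}$. Consequently, the difference
\begin{equation}\label{diff}
(-1)^k\omega_{k-1}(\partial\tau)-\omega_k(\tau)
\end{equation}
has modulus at most $1$, and it vanishes unless $\tau$ has an entry in $B_{k+1}\cup\dots\cup B_m$.

Write $\sigma_k=(x_0,\dots,x_k)$ and $a_k=\omega_k(c_z(\sigma_k))$, so that $a_{-1}=1$. By \eqref{avoid} and the properties of \eqref{diff},
\[
\big|(-1)^k\omega_{k-1}(\partial c_z(\sigma_k))-a_k\big|\leqslant(m-k)\varepsilon .
\]
Now expand $\partial c_z(\sigma_k)$ using (i). For $i<k$ the face $\partial_i\sigma_k$ omits $x_i$, so $|\omega_{k-1}(c_z(\partial_i\sigma_k))|\leqslant\varepsilon$ by \eqref{avoid}. The remaining face is $\sigma_{k-1}$. Thus
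\[
\big|(-1)^k\omega_{k-1}(\partial c_z(\sigma_k))-a_{k-1}\big|\leqslant k\varepsilon .
\]
Hence $|a_k-a_{k-1}|\leqslant m\varepsilon$ for $0\leqslant k\leqslant m$, and so $|a_m-1|\leqslant m(m+1)\varepsilon=1/2$. In particular, $c_z(\sigma_m)\ne0$.
\end{proof}

For Theorem~A we shall map a concrete cochain complex into a hypothetical finite resolution, and the corresponding chain complex into the dual of that resolution. Pairing the two maps and averaging will produce chains forbidden by Theorem~B.

\begin{proof}[Proof of Theorem A]
We \emph{claim} that $X$ has no resolution \eqref{res} by spaces with the gluing property.

The claim implies (i), by Lemma~\ref{glue}(i), and hence (ii) and (iii). To deduce (iv), let $Y_0=X$, and recursively embed $Y_k$ into an injective space $I^k$ and put $Y_{k+1}=I^k/Y_k$. For each $n\geqslant0$ we obtain a resolution
\[
0\to X\to I^0\to\dots\to I^{n-1}\to Y_n\to0 .
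\]
By the claim and Lemma~\ref{glue}(ii), there is $Z_n$ of density at most $\cc$ with $\Ext^{n+1}(Z_n,X)\cong\Ext^1(Z_n,Y_n)\neq0$. The $\ell_1$-sum of the spaces $Z_n$ contains each of them as a complemented subspace, so it satisfies (iv).

Suppose that the claim is false. By Lemma~\ref{shift} we may assume that there are operators $\iota\colon C(K)\to X$ and $q\colon X\to C(K)$ with $q\iota=I$, and a resolution \eqref{res} whose terms have the gluing property with a common constant $\lambda$. Put $m=n+1$, $J^{-1}=X$ and $J^m=\{0\}$. Let $r$ be any positive integer, and take the objects given by Lemma~\ref{tree}. All the bounds below will be independent of $r$.

\smallskip
\emph{Step 1: a complex with finite-rank homotopies.}
Give $\Lambda$ the topology generated by the sets $[u]=\{v\colon u\preceq v\}$ and their complements. Identifying each sequence with the set of its initial segments realises $\Lambda$ as a closed subset of $\{0,1\}^\Lambda$, so $\Lambda$ is compact and Hausdorff. It is scattered, since in any non-empty subset an element of maximal length is isolated. For $k\geqslant-1$ let
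\[
L_k=\big\{(v;\tau)\in\Lambda\times T^{k+1}\colon \bar v\preceq t\text{ for every entry $t$ of }\tau\big\}.
\]
In particular, $L_{-1}=\Lambda$. If $\bar v\not\preceq t$, then $\bar w\not\preceq t$ for all $w\in[v]$, so $L_k$ is closed in $\Lambda\times T^{k+1}$. Thus $L_k$ is compact and scattered, and $C(L_k)^*=\ell_1(L_k)$. For $k\geqslant0$ define $\delta\colon C(L_{k-1})\to C(L_k)$ by
\[
(\delta f)(v;\tau)=\sum_{i=0}^k(-1)^if(v;\partial_i\tau).
\]

For $F\in\Fin\Gamma$, let $v_F$ be the longest initial segment of $v$ with all entries in $F$. The map $v\mapsto v_F$ has finite range, and its fibres $[u]\setminus\bigcup_{\gamma\in F}[u\gamma]$ are clopen (the union being empty if $|u|=r$). Since $\overline{v_F}\preceq\bar v$, the formulae
\[
(R_Ff)(v;\tau)=f(v_F;\tau),\qquad (h_Ff)(v;\tau)=f\big(v_F;(\overline{v_F},\tau)\big)
\]
define finite-rank contractions $R_F\colon C(L_k)\to C(L_k)$ for $k\geqslant-1$ and $h_F\colon C(L_k)\to C(L_{k-1})$ for $k\geqslant0$. Expanding $(\delta f)(v_F;(\overline{v_F},\tau))$ gives
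\begin{equation}\label{homotopy}
h_F\delta=R_F-\delta h_F\quad\text{on }C(L_k),
\end{equation}
where the last term is absent if $k=-1$.

By the Stone--Weierstrass theorem, the indicator functions of the sets $([u]\times\{\tau\})\cap L_k$ span a dense subspace of $C(L_k)$. Such a function is fixed by $R_F$ as soon as $F$ contains the entries of $u$. Hence $C(L_k)$ has density at most $\cc$, and $R_Ff\to f$ in norm for every $f\in C(L_k)$.

\smallskip
\emph{Step 2: gluing.}
For $p\in K$ let $\pi(p)$ be the longest $v\in\Lambda$ with $p\in U_v$. Then $\pi^{-1}([u])=U_u$, so $\pi\colon K\to\Lambda$ is continuous. Also, $\pi(p_v)=v$. Put $\alpha_{-1}f=\iota(f\circ\pi)$ for $f\in C(\Lambda)$. We construct operators $\alpha_k\colon C(L_k)\to J^k$ such that
\begin{equation}\label{alpha}
\alpha_k\delta=d\alpha_{k-1},\qquad\|\alpha_k\|\leqslant\lambda\|d\|\|\alpha_{k-1}\|\qquad(0\leqslant k\leqslant m).
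\end{equation}
Given $\alpha_{k-1}$, let $\alpha_k$ be obtained by gluing the operators $u_F=d\alpha_{k-1}h_F$. If $k\geqslant1$, then $d\alpha_{k-1}\delta=dd\alpha_{k-2}=0$. So for every $k\geqslant0$ and $f\in C(L_{k-1})$, identity \eqref{homotopy} yields
\[
u_F\delta f=d\alpha_{k-1}R_Ff\longrightarrow d\alpha_{k-1}f .
\]
This proves \eqref{alpha}.

\smallskip
\emph{Step 3: lifting the points.}
We construct functionals $\mu(v;\tau)\in(J^k)^*$, for $(v;\tau)\in L_k$ and $-1\leqslant k\leqslant m$, with norms bounded independently of $r$, $v$ and $\tau$, such that
\begin{align}
d^*\mu(v;\tau)&=\sum_{i=0}^k(-1)^i\mu(v;\partial_i\tau)\qquad(k\geqslant0),\label{mu1}\\
\mu(v;\tau)&=\text{weak$^*$-}\!\lim_{\gamma\to\U_{v,e}}\mu(v\gamma;\tau).\label{mu2}
\end{align}
Here \eqref{mu2} is required whenever $|v|<r$, $e\in\{0,1\}$ and $\bar ve\preceq t$ for all entries $t$ of $\tau$. In that case $(v\gamma;\tau)\in L_k$ for $\U_{v,e}$-almost all $\gamma$, so the limit makes sense.

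For $k=-1$ let $\mu(v;\varnothing)$ be the functional $x\mapsto(qx)(p_v)$ on $X$. By Lemma~\ref{tree}(iii), it satisfies \eqref{mu2} for both values of $e$.

The dual of \eqref{res} is exact. By the open mapping theorem, there is a constant $D$ such that, for $0\leqslant k\leqslant m$, every $\xi\in(J^{k-1})^*$ with $d^*\xi=0$ equals $d^*\eta$ for some $\eta\in(J^k)^*$ with $\|\eta\|\leqslant D\|\xi\|$. (For $k=0$ no condition on $\xi$ is imposed. For $k=m$ the condition forces $\xi=0$.)

Suppose that the functionals of degree $k-1$ have been defined and have norms at most $A$. Fix $\tau\in T^{k+1}$, and let $t$ be the longest common initial segment of its entries. Thus $(v;\tau)\in L_k$ precisely when $\bar v\preceq t$. We define $\mu(v;\tau)$ by downward induction on $|v|$.
\begin{itemize}
\item Let $\bar v=t$. If $k\geqslant1$, the right-hand side of \eqref{mu1} is annihilated by $d^*$, by \eqref{mu1} in degree $k-1$ and the identity $\partial\partial=0$. Hence, for any $k\geqslant0$, we may choose a solution $\mu(v;\tau)$ of \eqref{mu1} of norm at most $D(k+1)A$.
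\item Let $\bar v$ be a proper initial segment of $t$. There is exactly one $e$ with $\bar ve\preceq t$, and we take \eqref{mu2} as the definition of $\mu(v;\tau)$. The norm bound is preserved. So is \eqref{mu1}, since $d^*$ is weak$^*$-continuous and each face $\partial_i\tau$ satisfies \eqref{mu2} with the same $v$ and $e$.
\end{itemize}
This completes the construction.

Now put $\theta(v;\tau)=\alpha_k^*\mu(v;\tau)\in\ell_1(L_k)$. There is a constant $C_0$, independent of $r$, such that
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $\|\theta(v;\tau)\|\leqslant C_0$, and $\theta(v;\tau)=0$ if $k=m$;
\item $\theta(v;\varnothing)$ is the unit mass at $v$;
\item $\delta^*\theta(v;\tau)=\sum_{i=0}^k(-1)^i\theta(v;\partial_i\tau)$ if $k\geqslant0$;
\item \eqref{mu2} holds with $\theta$ in place of $\mu$.
\end{enumerate}
Indeed, (a) follows from the norm bounds and $J^m=\{0\}$; (b) from $q\iota=I$ and $\pi(p_v)=v$; (c) from \eqref{alpha} and \eqref{mu1}; and (d) from the weak$^*$-continuity of $\alpha_k^*$.

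\smallskip
\emph{Step 4: passing to the finite tree.}
For $u\in\Lambda$ define a contraction $P_u\colon\ell_1(L_k)\to C_k(T)$ by
\[
(P_u\xi)(\tau)=\sum\big\{\xi(w;\tau)\colon u\preceq w,\ (w;\tau)\in L_k\big\}.
\]
Each of its finitely many coordinates is the integral of the indicator function of a clopen set, so $P_u$ is weak$^*$-continuous. We have $P_u\delta^*=\partial P_u$ and, coordinatewise, $|P_u\xi|\leqslant P_\varnothing|\xi|$. Furthermore, $P_u\xi$ is supported on tuples all of whose entries extend $\bar u$.

For $t\in T$ and a bounded function $\varphi$ from $\{v\colon\bar v=t\}$ to a finite-dimensional space, define an iterated limit recursively by
\[
\Lim_{\bar v=\varnothing}\varphi(v)=\varphi(\varnothing),\qquad
\Lim_{\bar v=te}\varphi(v)=\Lim_{\bar u=t}\ \lim_{\gamma\to\U_{u,e}}\varphi(u\gamma).
\]
This operation is linear, fixes constants, and preserves norm bounds and coordinatewise inequalities.

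Let $b\in\{0,1\}^r$. For a simplex $\sigma=(x_0,\dots,x_k)$ in $[z,r]$, where $z\in[0,r]$ and $-1\leqslant k\leqslant m$, write $b|\sigma=(b|x_0,\dots,b|x_k)$ and set
\[
a_z(b,\sigma)=\Lim_{\bar u=b|z}P_u\theta(u;b|\sigma)\in C_k(T).
\]
This chain is supported on tuples all of whose entries extend $b|z$, and it is zero if $k=m$. By (b) and (c),
\begin{equation}\label{chain}
a_z(b,\varnothing)=1,\qquad\partial a_z(b,\sigma)=\sum_{i=0}^k(-1)^ia_z(b,\partial_i\sigma)\quad(k\geqslant0).
\end{equation}

Let $k\geqslant0$ and $z\leqslant y<x_0$, and write $b|(y+1)=(b|y)e$. If $\bar u=b|y$, then all entries of $b|\sigma$ extend $\bar ue$. So (d) and the weak$^*$-continuity of $P_{u|z}$ give
\[
P_{u|z}\theta(u;b|\sigma)=\lim_{\gamma\to\U_{u,e}}P_{u|z}\theta(u\gamma;b|\sigma).
\]
Applying this for $y=z,\dots,x_0-1$ in turn, we obtain
\[
a_z(b,\sigma)=\Lim_{\bar v=b|x_0}P_{v|z}\theta(v;b|\sigma).
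\]
Consequently, for every $z\leqslant x_0$ we have, coordinatewise,
\begin{equation}\label{dom}
|a_z(b,\sigma)|\leqslant A(b,\sigma):=\Lim_{\bar v=b|x_0}P_\varnothing\big|\theta(v;b|\sigma)\big| .
\end{equation}
The non-negative chain $A(b,\sigma)$ has norm at most $C_0$. It does not depend on $z$, and it depends on $b$ only through $b|x_k$.

\smallskip
\emph{Step 5: averaging over the branches.}
For $t\in T$ let $f_b(t)\in[0,r]$ be the length of the longest common initial segment of $t$ and $b$. Applying $f_b$ to each entry of a tuple induces linear maps $(f_b)_*\colon C_k(T)\to C_k([0,r])$ that commute with $\partial$. For a $k$-simplex $\sigma=(x_0,\dots,x_k)$ in $[0,r]$, where $0\leqslant k\leqslant m$, for $z\leqslant x_0$ and for $B\subseteq[0,r]$, define
\begin{align*}
c_z(\sigma)&=2^{-r}\sum_{b\in\{0,1\}^r}(f_b)_*a_z(b,\sigma),\\
\nu_\sigma(B)&=2^{-r}\sum_{b\in\{0,1\}^r}\ \sum_{\tau=(t_0,\dots,t_k)}A(b,\sigma)(\tau)\sum_{l=0}^k\mathbf 1_B(f_b(t_l)).
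\end{align*}

We check the hypotheses of Theorem~B with $C=(m+1)C_0$. If $t$ extends $b|z$, then $f_b(t)\geqslant z$, so $c_z(\sigma)\in C_k([z,r])$. Condition (i) follows from \eqref{chain}, and condition (ii) from \eqref{dom}. The mass of $\nu_\sigma$ is at most $(k+1)C_0\leqslant C$.

For the rest of (iii), fix $b|x_k$. This fixes $A(b,\sigma)$, while the remaining digits of $b$ are independent and uniformly distributed. For a given $t\in T$, the event $f_b(t)\geqslant x_k+j$ is either empty or prescribes $j$ of these digits, so its conditional probability is at most $2^{-j}$. Therefore
\[
\nu_\sigma([x_k+j,r])\leqslant(k+1)C_02^{-j}\leqslant C2^{-j}.
\]

Since $m$ and $C$ do not depend on $r$, we may take $r$ to be the integer provided by Theorem~B. But $c_z(\sigma)=0$ for all $m$-simplices $\sigma$ and all $z$. This contradiction proves the claim, and with it the theorem.
\end{proof}

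\subsection{Condensed Abelian groups}
The relevance of the injective dimension of $c_0$ to condensed mathematics was pointed out by Clausen and Scholze; see the introduction of \cite{lhs}. We spell out the resulting corollary. For a compact Hausdorff space $S$, let $\Z[S]$ be the free condensed Abelian group on $S$, as in \cite{scholze}.

\begin{corollary}
Let $S$ be the one-point compactification of $\N$, or $\beta\N\setminus\N$, or a product of two infinite compact Hausdorff spaces. Then $\Z[S]$ has infinite projective dimension in the category of condensed Abelian groups. In particular, this is true of the tensor square $\Z[\beta\N\times\beta\N]$ of the projective object $\Z[\beta\N]$.
\end{corollary}

\begin{proof}
Theorem~A applies to the real Banach space $C(S)$; for products, $C(S)$ contains a complemented copy of $c_0$ by \cite{cembranos}. Take a hypercover $S_\bullet\to S$ by extremally disconnected compact spaces. Then $\Z[S_\bullet]$ is a projective resolution of $\Z[S]$, and by \cite[Theorem~3.3]{scholze} the induced complex
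\[
0\to C(S)\to C(S_0)\overset{\delta}{\to} C(S_1)\overset{\delta}{\to}\cdots
\]
is exact. The spaces $C(S_k)$ are injective by the Goodner--Nachbin theorem.

If $\Z[S]$ had projective dimension at most $n$, there would be a morphism $s\colon\Z[S_n]\to\Z[S_{n+1}]$ with $\partial s\partial=\partial$. On each piece of some finite clopen partition of $S_n$, such a morphism is given by a finite integer combination of continuous maps into $S_{n+1}$. It therefore induces a bounded operator $s^*\colon C(S_{n+1})\to C(S_n)$ with $\delta s^*\delta=\delta$. Then $I-s^*\delta$ projects $C(S_n)$ onto $\ker\delta$, which is thus injective. Truncating the complex at $\ker\delta$ contradicts Theorem~A(iii).
\end{proof}

Our proof uses the large supply of disjoint clopen sets in $\beta\N\setminus\N$, and it does not decide what happens for an arbitrary compact space. We leave the following question open.

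\begin{quote}
\emph{Let $S$ be a compact Hausdorff space such that $C(S)$ has finite injective dimension. Must $C(S)$ be injective?}
\end{quote}

\end{document}
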